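\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Percolation of streamlines]{Percolation of streamlines for steady Gaussian divergence-free drift}
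\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a steady, smooth, mean-zero Gaussian incompressible flow in three dimensions carries a positive fraction of its particles to infinity without molecular diffusion, provided that its spectrum is nondegenerate and its energy spectrum diverges like a power, however small, at small wavenumbers. The flux of the streamlines that leave a ball of radius $r$ forever grows faster than $r$, and so exceeds what any constant diffusivity would produce. The result is nonperturbative, and it survives the addition of an arbitrary independent, stationary, incompressible flow with finite moments. In dimensions five and higher it also holds for flows whose spectral density is bounded. The proof compares the flow with one that has sources, and shows that a single streamline is rarely able to detect them.
\end{abstract}

\maketitle

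\section{Introduction}

The subject of this paper is the long-time behavior of the solution of
\begin{equation}\label{intro_ode} \dot X_t=b(X_t)\;\;\textrm{in}\;\;\R^d\;\;\textrm{with}\;\;X_0=0,\end{equation}
where $d\geq 3$ and $b$ is a stationary, divergence-free random drift. Equation \eqref{intro_ode} describes the characteristics of
\begin{equation}\label{intro_pde}\partial_t\rho=\kappa\Delta\rho+b\cdot\nabla\rho\end{equation}
at $\kappa=0$. For $\kappa>0$, equation \eqref{intro_pde} homogenizes when $b$ is ergodic and has a stationary, square integrable stream matrix, and Fehrman \cite{Feh} has extended this theory to drifts that are ergodic only in space and time jointly. The lower bound obtained there for the homogenized matrix is the molecular one. This leaves open the question for which the model was introduced \cite{Tay,Kra}: does the flow transport particles by itself? For a steady flow with mean zero, the first thing to decide is whether its streamlines go to infinity at all.

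We consider drifts of the form
\begin{equation}\label{intro_sum} b=b^0+b^1,\;\;\textrm{with $b^0$ and $b^1$ stationary and independent.}\end{equation}
The background $b^0$, which may be zero, is only required to satisfy
\begin{equation}\label{intro_back} b^0\in C^1(\R^d;\R^d)\;\textrm{and}\;\nabla\cdot b^0=0\;\;\textrm{almost surely},\qquad \E\big[\sup\nolimits_{B_1}|b^0|^p\big]<\infty\;\;\textrm{for every}\;p<\infty.\end{equation}
The field $b^1$ is centered and Gaussian. For $P(\xi)=I-|\xi|^{-2}\xi\otimes\xi$, for some $\sigma>0$, and for some $q\in C^\infty_c(B_1)$ with integral one, its covariance is
\begin{equation}\label{intro_cov}\E\left[b^1(x)\otimes b^1(0)\right]=\sigma^2\int_{\R^d}e^{i\xi\cdot x}\,|\hat q(\xi)|^2\,|\xi|^{-a}P(\xi)\dd\xi,\end{equation}
where the exponent $a$ satisfies
\begin{equation}\label{intro_exp} \textrm{either}\;\;2<a<d,\qquad\textrm{or}\;\;a=0\;\;\textrm{and}\;\;d\geq5.\end{equation}
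We collect these conditions in the standing assumption
\begin{equation}\label{steady}\textrm{Assume \eqref{intro_sum}, \eqref{intro_back}, \eqref{intro_cov}, and \eqref{intro_exp}.}\end{equation}
The drift then grows sublinearly, so it generates a global, volume-preserving flow $\Phi_t$. Writing $\nu$ for the outward normal and $\mathsf{a}$ for surface measure, we define the capacity of the ball $B_r$ to be the mean flux of the streamlines that escape from it:
\[\capa(r)=\E\int_{\partial B_r}(b\cdot\nu)^+\,\one\left\{\Phi_t(x)\notin\overline{B}_r\;\textrm{for every}\;t>0,\;\textrm{and}\;|\Phi_t(x)|\to\infty\right\}\mathsf{a}(\mathrm{d}x).\]

\begin{thm}\label{thm_main} Assume \eqref{steady}. Then
\begin{equation}\label{main_1}\P\Big(\lim_{t\to\infty}|X_t|=\infty\Big)>0.\end{equation}
Furthermore,
\begin{equation}\label{main_2}\lim_{r\to\infty}\frac{\capa(r)}{r}=\infty\qquad\textrm{and}\qquad\liminf_{t\to\infty}\P\Big(\sup_{s\leq t}|X_s|\geq t^{\frac{1}{d-1}}\Big)>0.\end{equation}
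\end{thm}

If $b$ is ergodic, then \eqref{main_1} says that almost surely a positive fraction of space is filled by streamlines that tend to infinity.

We make three remarks on the scope of the theorem. The first concerns Gaussian flows. Let $b$ be a stationary, divergence-free Gaussian field whose spectral density $\hat C$ satisfies, for some $c>0$, $\vartheta\in(0,1)$, and $a$ as in \eqref{intro_exp},
\[\int_{\R^d}(1+|\xi|^4)\operatorname{tr}\hat C(\xi)\dd\xi<\infty\qquad\textrm{and}\qquad\hat C(\xi)\geq c\,|\xi|^{-a}e^{-|\xi|^\vartheta}P(\xi).\]
There are Gevrey bump functions with $|\hat q(\xi)|\leq Ce^{-|\xi|^\vartheta}$. We can therefore split off an independent field of the form \eqref{intro_cov}, and Theorem~\ref{thm_main} applies. In $d=3$ the condition $a>2$ means that the energy spectrum is at least $k^{-\ve}$ near $k=0$, for some $\ve>0$. An example is $\hat C=|\xi|^{-5/2}e^{-|\xi|^{1/2}}P$, which defines a smooth, centered, isotropic, and mixing flow. In $d\geq5$ the case $a=0$ covers flows that have a stationary, square integrable stream matrix, and which therefore belong to the class considered in \cite{Feh}.

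The second concerns the strength of the transport. In $d=3$, molecular diffusion alone removes the flux $4\pi\kappa r$ from a ball of radius $r$. Hence $\capa(r)/4\pi r$ is an eddy diffusivity at scale $r$, and \eqref{main_2} shows that it diverges even though $\kappa=0$. No parameter is assumed to be small or large. For instance, $b^0$ can be a strong cellular flow all of whose streamlines are bounded, and $\sigma$ can be arbitrarily small.

The third concerns what is not proved. We obtain no central limit theorem for \eqref{intro_ode}, and we do not expect the rates in \eqref{main_2} to be sharp. The case $a\leq2$ remains open in $d=3$ and $d=4$. In particular, we say nothing about three-dimensional flows with short-range correlations.

\subsection{Elements of the proof.} Escaping streamlines are easy to produce if we give up incompressibility. Let $U$ be a union of $n$ balls of radius $r$, and add to $b$ a field $h$ that has a source inside each ball. The fluid that is created has to leave, so $b+h$ has a definite flux of streamlines that start on $\partial U$ and do not return.

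The laws of $b$ and $b+h$ are mutually singular, even outside $U$, because the flux through a closed surface reveals the sources. A streamline $\Gamma$, however, only sees the field near itself. If the sources can be drained to infinity by a flow $w$ that stays away from $\Gamma$, then $h-w$ is divergence-free and agrees with $h$ near $\Gamma$. From the point of view of $\Gamma$, adding $h$ is then a Cameron--Martin shift. Proposition~\ref{prop_compare} shows that $b$ itself has long streamlines if the total cost of these shifts is smaller than the total strength of the sources.

The obstacle is that $\Gamma$ may build a wall around some of the sources. A wall of size $R$ uses a length $R^{d-1}$ of streamline. Because the flow preserves volume, this makes walls rare when the sources form a set of dimension larger than one. In $d\geq5$ such a set is affordable and the proof is short. In $d=3$ our bound on the cost only allows dimension one. Volume preservation then gives the same bound at every scale, and the sum over scales diverges.

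Most of the paper is spent removing this logarithm. A source is obstructed only if most lines passing near it meet $\Gamma$ on \emph{both} sides. An obstruction at scale $R$ therefore contains many points of $\Gamma$ which, looking along a line, see the earlier part of $\Gamma$ across a gap of size comparable to $R$. We place the sources along a Cauchy random walk. This has the effect that the further a point is from the sources, the longer is the past of the excursion through it, and so the smaller is the gap that it sees. A quantity that decreases in $R$ is comparable to $R$ at a bounded number of scales only. This makes the sum converge.

\subsection{Overview of the literature.} The problem goes back to Kraichnan \cite{Kra}, whose simulations of frozen isotropic Gaussian flows showed trapping in two dimensions but not in three. Isichenko \cite{Isi} reviews its role in turbulent transport and in the wandering of magnetic field lines. In the plane, streamlines are level lines of the stream function. Alexander \cite{Ale} proved that these are bounded for a large class of stationary fields, and Avellaneda, Elliott, and Apelian \cite{AEA} studied the effect of a mean flow. Duminil-Copin, Rivera, Rodriguez, and Vanneuville \cite{DRRV} showed that nodal hypersurfaces of Gaussian fields are unbounded in $d\geq3$, but streamlines in three dimensions are not level sets. Enciso, Peralta-Salas, and Romaniega \cite{EPR} proved that Gaussian Beltrami fields have a positive density of invariant tori, so one should not expect the probability in \eqref{main_1} to be one.

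Limit theorems without molecular diffusion have relied on a dominant mean flow in a weak coupling limit, as in Kesten and Papanicolaou \cite{KesPap}, or on decorrelation in time, as in Komorowski and Papanicolaou \cite{KomPap} and Fannjiang and Komorowski \cite{FanKom}. With molecular diffusion, or for random walks, the theory under a square integrable stream matrix is due to Oelschl\"ager \cite{Oel}, Kozma and T\'oth \cite{KozTot}, and Fehrman \cite{Feh}, among others. Armstrong, Bou-Rabee, and Kuusi \cite{ABK} proved the superdiffusion predicted in \cite{BouGeo} when the stream matrix has a small positive Hurst exponent. In $d=3$ our flows have Hurst exponent $(a-1)/2\in(1/2,1)$. The closest discrete analogue of \eqref{intro_ode} is the Lorentz mirror model, for which Elboim, Gloria, and Hern\'andez \cite{EGH} proved diffusive behavior over long finite times in $d\geq4$ at small density. We know of no earlier proof of \eqref{main_1} for a smooth, centered, isotropic Gaussian flow in any dimension.

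Several ingredients of the proof are borrowed. Tilting an environment by a flow that has a source is the idea behind Sabot's proof \cite{Sab} of transience in Dirichlet environments. Forcing long trajectories by a conservation law is in the spirit of Kozma and Sidoravicius \cite{KozSid}. Inequality \eqref{kac} is a form of Kac's lemma, and the stopping argument in Proposition~\ref{prop_compare} is the usual way to estimate a Hellinger distance along a filtration \cite[Chapter~V]{JacShi}.

\subsection{Organization of the paper.} Section~\ref{sec_compare} contains the comparison with a flow that has sources, and the construction of draining flows. Section~\ref{sec_cost} bounds the cost of a single excursion when $a>2$. The sources are chosen in Section~\ref{sec_sources}, and Theorem~\ref{thm_main} is proved in Section~\ref{sec_proof}.

\section{The comparison with a flow with sources}\label{sec_compare}

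Throughout, $r$ is larger than a fixed large constant, $A\geq r$, and $\phi\geq1$. The set $S=\{Y_1,\ldots,Y_n\}$ consists of distinct points, and $U=S+B_r$. Sums over $R$ run over $\mcR=\{2^jr\colon j\geq0\}$. The constants $c$ and $C$ may depend on $d$ and on the data in \eqref{steady}, but never on $r$, $A$, $\phi$, $n$, or $S$.

\subsection{Excursions} The normal $\nu$ to $\partial U$ is defined away from the intersections of the spheres, which have zero surface measure. Let $v$ be a $C^1$ vector field and let $x\in\partial U$ satisfy $v(x)\cdot\nu>0$. The \emph{excursion} from $x$ is the integral curve $(\gamma_t)$ of $v$ started at $x$ and stopped at the first time $\tau>0$ at which $\gamma_\tau\in\overline U$ or $|\gamma_\tau-x|=A$. It is \emph{long} if $\tau<\infty$ and $\gamma_\tau\notin\overline U$. We write $\Gamma_x$ for the closure of its range, set $\Gamma_x=\{x\}$ if $v(x)\cdot\nu\leq0$, and count excursions with the flux measure
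\[\Pi_v(\mathrm{d}x)=(v\cdot\nu)^+\,\mathsf{a}(\mathrm{d}x)\;\;\textrm{on}\;\;\partial U.\]

\begin{lem}\label{lem_flux} Let $\nabla\cdot v$ be supported in $U$. Then, for every Borel function $H\geq0$,
\begin{equation}\label{kac}\int\!\!\int_0^\tau H(\gamma_t)\dd t\,\Pi_v(\mathrm{d}x)\leq\int_{(S+B_{2A})\setminus\overline U}H,\end{equation}
and
\begin{equation}\label{outflow}\Pi_v(\textrm{long})\geq\int_U\nabla\cdot v.\end{equation}
\end{lem}

\begin{proof} The map $(x,t)\mapsto\gamma_t$ is injective on $\{0<t<\tau\}$, because $x$ is the first point of $\overline U$ on the backward orbit of $\gamma_t$. Its Jacobian is $v(x)\cdot\nu$ by Liouville's formula. This gives \eqref{kac}. Taking $H=1$ shows that $\tau<\infty$ for $\Pi_v$-a.e.\ $x$.

Consider the excursions that end in $\overline U$ and have $\tau>\ve$. Their last $\ve$ units of time fill a set whose volume is $\ve$ times their flux. Each point of this set is reached by flowing backward, outside $\overline U$ and for a time at most $\ve$, from a point of $\partial U$ at which $v\cdot\nu\leq0$ or $\nu$ is undefined. By the area formula the volume is at most $\ve\int_{\partial U}(v\cdot\nu)^-$. Letting $\ve\to0$ shows that the returning flux is at most $\int_{\partial U}(v\cdot\nu)^-$, and \eqref{outflow} follows from the divergence theorem.\end{proof}

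\subsection{The Cameron--Martin comparison} Let $\mcH$ be the Cameron--Martin space of $b^1$ (see \cite[Chapter~2]{Bog}). Up to a constant, $b^1$ is obtained by applying $q*|\nabla|^{-a/2}$ to the divergence-free part of a white noise. Therefore
\begin{equation}\label{cm}\|q*g\|_{\mcH}\leq C\|g\|_{\dot H^{a/2}}\;\;\textrm{for every divergence-free}\;\;g\in\dot H^{a/2}(\R^d;\R^d).\end{equation}
A \emph{source field} for $S$ is a smooth vector field $h$ whose divergence is supported in $U$ and has integral $nr$. Given $h$, the \emph{cost} of a compact set $\Gamma$ is
\[\mcI(\Gamma)=\inf\left\{\|g\|_{\mcH}^2\colon g\in\mcH\;\textrm{and}\;g=h\;\textrm{on}\;\Gamma+\overline B_1\right\}\in[0,\infty].\]
It is lower semicontinuous in $\Gamma$, and hence measurable. The total cost of $\phi h$ is
\[\mcE(\phi)=\E\left[\int\left(\phi^2\mcI(\Gamma_x)\wedge1\right)\Pi_b(\mathrm{d}x)+\phi^2\int_{\partial U}\mcI(\{x\})\,\mathsf{a}(\mathrm{d}x)\right].\]
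The excursions in this formula are those of the incompressible field $b$.

\begin{prop}\label{prop_compare} Assume \eqref{steady}. Let $S$ and its source field $h$ be independent of $(b^0,b^1)$. Then
\[\phi nr\leq2\,\E\left[\Pi_b(\textrm{long})\right]+C\mcE(\phi).\]
\end{prop}

\begin{proof} By conditioning we may assume that $S$ and $h$ are deterministic. Fix $x\in\partial U$ at which $\nu$ is defined, let $F(v)=(v(x)\cdot\nu)^+$, and let $\mcL$ be the set of fields whose excursion from $x$ is long. In view of \eqref{outflow} for $v=b+\phi h$, it suffices to prove that
\begin{equation}\label{cmp_1}\E\left[(F\one_\mcL)(b+\phi h)\right]\leq2\,\E\left[(F\one_\mcL)(b)\right]+3\,\E\left[F(b)\left(\phi^2\mcI(\Gamma_x)\wedge1\right)\right]+C\phi^2\mcI(\{x\}),\end{equation}
and to integrate in $x$.

Tile $\R^d$ by closed cubes of diameter one, and explore a field $v$ as follows. Let $K_1$ be the union of the cubes that contain $x$. If the excursion reaches $\partial K_j$, form $K_{j+1}$ by adding the cubes that contain the first point at which it does so. Otherwise let $K_{j+1}=K_j$. Then $K_{j+1}$ is determined by $v|_{K_j}$, and the sequence is constant after a deterministic number $N$ of steps. The excursion is determined by $v|_{K_N}$, and $K_N\subseteq\Gamma_x+\overline B_1$. For $v=b$, let $\mcF_j$ be generated by $b^0$, $K_j$, and $b|_{K_j}$.

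For a union of cubes $K$, let $g_K$ be the element of $\mcH$ of least norm that equals $\phi h$ on $K$. Let $I_j=\|g_{K_j}\|_\mcH^2$, with $I_j=\infty$ if there is no such element. The sequence $I_j$ is nondecreasing and predictable, $I_1\leq\phi^2\mcI(\{x\})$ is deterministic, and $I_N\leq\phi^2\mcI(\Gamma_x)$. Since $|\phi h(x)|\leq CI_1^{1/2}$, the left side of \eqref{cmp_1} is at most $CI_1$ when $I_1>1$. We may therefore assume that $I_1\leq1$. The last index $j_*\leq N$ with $I_{j_*}\leq1$ is then a stopping time.

Let $\chi(g)$ be the Gaussian variable associated with $g\in\mcH$. It is independent of $b^1|_K$ if $g$ vanishes on $K$. It is a function of $b^1|_K$ if $g$ is orthogonal to all elements that vanish on $K$, which is the case for $g_K$. For $K\subseteq K'$ the difference $g_{K'}-g_K$ vanishes on $K$. Hence, given $\mcF_j$ and for $j<j_*$, the increment $\chi(g_{K_{j+1}})-\chi(g_{K_j})$ is centered Gaussian with variance $I_{j+1}-I_j$. In particular
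\[L_j=\exp\left(\chi(g_{K_j})-\tfrac12I_j\right),\]
stopped at $j_*$, is a martingale. On each event $\{j_*=j,\;K_j=K\}$, the function $F\one_{\mcL\cup\{j_*<N\}}$ depends only on the restriction of the field to $K$, and so does the event itself. Applying the Cameron--Martin theorem with the shift $g_K$ on each of these events gives
\[\E\left[(F\one_\mcL)(b+\phi h)\right]\leq\E\left[L_{j_*}F\one_{\mcL\cup\{j_*<N\}}\right],\]
where everything on the right is evaluated at $b$.

For $L>0$ we have $L\leq2+2(\sqrt L-1)^2\leq2+2(L-1-\log L)$. Moreover,
\[\E\left[L_{j_*}-1-\log L_{j_*}\,\middle|\,\mcF_1\right]=L_1-1-\log L_1+\tfrac12\E\left[I_{j_*}-I_1\,\middle|\,\mcF_1\right],\]
and $\|L_1-1-\log L_1\|_{L^2(\P)}\leq CI_1$. Since $F$ is $\mcF_1$-measurable and square integrable,
\[\E\left[L_{j_*}F\one_{\mcL\cup\{j_*<N\}}\right]\leq2\,\E[F\one_\mcL]+2\,\E\left[F\one_{\{I_N>1\}}\right]+\E\left[F\,(I_N\wedge1)\right]+CI_1.\]
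This proves \eqref{cmp_1}.\end{proof}

\subsection{Draining the sources} Let $\varpi_i$ be the uniform probability density on $B(Y_i,r/4)$, and for $R>0$ let
\[V_R(y)=r\sum_{i=1}^n(R+|y-Y_i|)^{1-d}.\]
We will use without comment that $V_R(y)$ changes by a bounded factor when $R$ does, or when $y$ moves by $O(R)$. We also note that
\begin{equation}\label{avg_V}\fint_{B(y,2\rho)}V_r\leq CV_{\rho\vee r}(y)\;\;\textrm{for every}\;\;\rho>0.\end{equation}

Suppose that, for each $i$ and each $R\in\mcR$, a Borel family of segments has been declared \emph{$(i,R)$-admissible}. A point $z$ is \emph{$(i,R)$-open} if $[z,z+u]$ is admissible for at least a quarter, in measure, of the vectors $u\in B_R$. Let $\ve_0=2^{-d-3}|B_1|$.

\begin{lem}\label{lem_drain} Suppose that, for every $i$ and $R$, the points of $B(Y_i,R)$ that are not $(i,R)$-open have measure at most $\ve_0R^d$. Then there is a vector field $w=\sum_i(w_{i,0}+\sum_Rw_{i,R})$ with $\nabla\cdot w=r\sum_i\varpi_i$ such that
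\[|w_{i,0}|\leq Cr^{2-d}\one_{B(Y_i,r/2)}\qquad\textrm{and}\qquad|w_{i,R}|\leq CrR^{1-d}\one_{B(Y_i,2R)},\]
and such that, for every Borel function $H\geq0$,
\begin{equation}\label{drain_1}\int H|w_{i,R}|\leq r\sup\Big\{\int_\Sigma H\colon\Sigma\;\textrm{is $(i,R)$-admissible}\Big\}.\end{equation}
In particular, $|w|\leq CV_r$ and $\sum_{R'\geq R}\sum_i|w_{i,R'}|\leq CV_R$.
\end{lem}

\begin{proof} Fix $i$. We construct a random polygonal path. Let $Z_0$ have density $\varpi_i$, and independently let $Z_r$ be uniform on the $(i,r)$-open points of $B(Y_i,r/2)$. These fill at least $7/8$ of that ball. Suppose that $Z_R\in B(Y_i,R)$ is $(i,R)$-open. Choose $u$ uniformly among the vectors in $B_R$ for which $[Z_R,Z_R+u]$ is $(i,R)$-admissible and $Z_R+u$ is $(i,2R)$-open, and let $Z_{2R}=Z_R+u$. By the choice of $\ve_0$, these vectors fill at least $1/8$ of $B_R$.

It follows that $(Z_R,u)$ has density at most $CR^{-2d}$, and hence that $Z_R+tu$ has density at most $CR^{-d}$ for each $t\in[0,1]$. Define $w_{i,R}$ by letting $\int\varphi\cdot w_{i,R}$ be $r$ times the expectation of $\int_0^1\varphi(Z_R+tu)\cdot u\dd t$. Define $w_{i,0}$ in the same way from the segment $[Z_0,Z_r]$. The pointwise bounds and \eqref{drain_1} are immediate. The divergence of $w_{i,R}$ is $r$ times the difference of the densities of $Z_R$ and $Z_{2R}$, so the divergences telescope.\end{proof}

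\section{The cost of an excursion}\label{sec_cost}

In this section $2<a<d$, and all estimates are deterministic. We fix exponents
\[\alpha=a+d-3>d-1,\qquad\beta\in(d-1,\alpha\wedge d),\qquad\lambda=\alpha/\beta>1,\]
and we let $\psi(t)=(1+t)^{-\beta}$. Let $\eta\in C^\infty_c(B_1)$ be radial with integral one, and let $\eta_\rho=\rho^{-d}\eta(\cdot/\rho)$. The source field is
\begin{equation}\label{source}h=q*\eta*h_0,\qquad h_0=r\sum_{i=1}^n\nabla\Delta^{-1}\varpi_i.\end{equation}
The density of the sources is measured by
\[M_R=R^{d-2}V_R,\qquad W_R=(1+M_R)^2\one_{\{\dist(\cdot,S)\leq20R\}},\qquad J=\sum_RR^{1-\alpha}M_R^2.\]
Sums over $\rho$ run over $\{1,2,4,\ldots\}$.

\subsection{A divergence-free extension} The draining flow is rough, but it has to be reproduced only near the excursion. We discard the rest by cutting off a stream matrix at each scale.

\begin{lem}\label{lem_extend} Let $\Gamma$ be compact, and let $G$ be a bounded, divergence-free field that tends to zero at infinity. Let $O_\rho(y)=\inf_{e\in\R^d}\fint_{B(y,2\rho)}|G-e|$. If the right side below is finite, then there is a divergence-free field $g$ that equals $\eta*G$ on $\Gamma+B_2$ and satisfies
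\begin{equation}\label{extend}\|g\|^2_{\dot H^{a/2}}\leq C\sum_\rho\rho^{-a}\int_{\Gamma+B_{3\rho}}O_\rho^2.\end{equation}
\end{lem}

\begin{proof} The field $k^\rho=\nabla\Delta^{-1}(\eta_\rho-\eta_{2\rho})$ is odd, and it is supported in $B_{2\rho}$ by Newton's theorem. The skew-symmetric matrix $s^\rho_{ij}=k^\rho_j*G_i-k^\rho_i*G_j$ therefore satisfies
\[\nabla\cdot s^\rho=(\eta_\rho-\eta_{2\rho})*G\qquad\textrm{and}\qquad|\nabla^ls^\rho|\leq C_l\rho^{1-l}O_\rho\;\;\textrm{for every}\;\;l\geq0.\]
Let $\varphi_\rho$ be a cutoff at scale $\rho$ that equals one on $\Gamma+B_{2\rho}$ and is supported in $\Gamma+B_{3\rho}$. The field $g^\rho=\nabla\cdot(\varphi_\rho s^\rho)$ is divergence-free, and $\|\nabla^lg^\rho\|_{L^2}\leq C_l\rho^{-l}o_\rho$ for $o_\rho=\|O_\rho\|_{L^2(\Gamma+B_{3\rho})}$. For $\rho\leq\rho'$, interpolation gives
\[|\langle g^\rho,g^{\rho'}\rangle_{\dot H^{a/2}}|\leq\|g^\rho\|_{L^2}\|g^{\rho'}\|_{\dot H^a}\leq C(\rho/\rho')^{a/2}\,(\rho^{-a/2}o_\rho)\,((\rho')^{-a/2}o_{\rho'}).\]
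By Schur's test, $g=\sum_\rho g^\rho$ converges in $\dot H^{a/2}\subset L^{2d/(d-a)}$ and satisfies \eqref{extend}. On $\Gamma+B_2$ the sum telescopes to $\eta*G$.\end{proof}

\subsection{Obstructions} Let $\Gamma=\Gamma_x$ be an excursion of $b$ with $\tau<\infty$, and let $\mu$ be its arc length measure. We have $\diam\Gamma\leq2A$, and
\begin{equation}\label{length}\mu(B(y,\rho))\geq\rho/2\;\;\textrm{whenever}\;\;y\in\Gamma\;\;\textrm{and}\;\;\rho\leq\diam\Gamma.\end{equation}
For $\bar R=R\wedge2A$, the \emph{depth} of a segment $\Sigma$ at scale $R$ is
\[D_R(\Sigma)=\int\psi(\dist(y,\Sigma))\one_{\{\dist(y,\Sigma)\leq7\bar R\}}\,\mu(\mathrm{d}y).\]
Suppose that $\diam\Gamma\geq1$. If $t_0=\dist(\Gamma,\Sigma)\leq6\bar R$, then \eqref{length} gives $D_R(\Sigma)\geq c\psi(t_0)$. This has two consequences. There is a constant $\delta_0\in(0,1)$ such that
\begin{equation}\label{depth_1}D_R(\Sigma)\leq\delta_0\;\;\textrm{implies}\;\;\dist(\Gamma,\Sigma)>3.\end{equation}
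And, for every segment,
\begin{equation}\label{depth_2}\int(1+\dist(y,\Sigma))^{-\alpha}\one_{\{\dist(y,\Sigma)\leq6\bar R\}}\,\mu(\mathrm{d}y)\leq(1+t_0)^{\beta-\alpha}D_R(\Sigma)\one_{\{t_0\leq6\bar R\}}\leq CD_R(\Sigma)^\lambda.\end{equation}

\begin{definition} A point $z$ is \emph{$(R,\delta)$-blocked} if $D_R([z,z+u])>\delta$ for more than three quarters of the vectors $u\in B_R$. The pair $(y,R)$ is \emph{$\delta$-obstructed} if the $(R,\delta)$-blocked points of $B(y,2R)$ have measure larger than $\ve_0R^d$.\end{definition}

Let $S_R$ be a maximal $R$-separated subset of $S$, and let
\[\Theta(y,R)=\sum_{\delta\in\{2^{-j}\delta_0\colon j\geq0\}}\delta^\lambda\,\one\{(y,R)\;\textrm{is $\delta$-obstructed}\}.\]
From a point outside $B(x,15A)$, the segments in at least half of the directions have zero depth. Hence there is a constant $C_1\geq4$ such that $\Theta(y,R)=0$ whenever $R>C_1A$.

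\begin{prop}\label{prop_cost} If $\diam\Gamma<1$, or if $\Gamma=\{x\}$ for some $x\in\partial U$, then $\mcI(\Gamma)\leq CJ(x)$. Otherwise,
\[\mcI(\Gamma)\wedge1\leq CJ(x)+C\sum_{R\leq C_1A}\Big(R^{-\alpha}\int W_R\dd\mu+\sum_{y\in S_R}W_R(y)\Theta(y,R)\Big).\]
\end{prop}

\begin{proof} \emph{Step 1: the draining flow.} If $\diam\Gamma<1$, we call a segment admissible if it misses $B(x,4)$. Every point outside $\overline B(x,4)$ is then open, so Lemma~\ref{lem_drain} applies.

Let $\diam\Gamma\geq1$. If some pair $(y,R)$ with $y\in S_R$ is $\delta_0$-obstructed, then the right side of the claim is bounded below and there is nothing to prove. Otherwise let $\delta(y,R)$ be the infimum of the values $2^{-j}\delta_0$ at which $(y,R)$ is not obstructed. The pair is not $\delta(y,R)$-obstructed, by monotone convergence if $\delta(y,R)=0$, and $\delta(y,R)^\lambda\leq C\Theta(y,R)$. For each $i$ and $R$ choose $y_{i,R}\in S_R$ with $|y_{i,R}-Y_i|\leq R$, and call $\Sigma$ admissible for $(i,R)$ if $D_R(\Sigma)\leq\delta(y_{i,R},R)$. Lemma~\ref{lem_drain} again applies.

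In both cases $w=0$ on $\Gamma+B_3$, by \eqref{drain_1}, \eqref{depth_1}, and the fact that $\dist(\Gamma,S)\geq r$. The field $G=h_0-w$ is divergence-free and satisfies $|G|\leq CV_r$. If $g$ is given by Lemma~\ref{lem_extend}, then $q*g=h$ on $\Gamma+\overline B_1$. By \eqref{cm}, it remains to bound the right side of \eqref{extend}.

\emph{Step 2: the scales $\rho>\diam\Gamma$.} By \eqref{avg_V} and $a<d$, these scales contribute at most
\[C\sum_\rho\rho^{d-a}V_{\rho\vee r}(x)^2\leq C\sum_RR^{d-a}V_R(x)^2=CJ(x).\]
This proves the first assertion. For $\rho\leq\diam\Gamma$ we write
\[G=G'_\rho-\sum_{R>\rho}\sum_iw_{i,R},\]
and we estimate the contributions of the two parts separately.

\emph{Step 3: the contribution of $G'_\rho$.} By \eqref{length}, for every $H\geq0$,
\[\int_{\Gamma+B_{3\rho}}H\leq C\rho^{d-1}\int\sup_{B(y,4\rho)}H\;\mu(\mathrm{d}y).\]
Fix $y\in\Gamma$ and let $\ell=\dist(y,S)\in[r,2A]$. If $\rho\leq\ell/20$, then $G'_\rho=h_0$ on $B(y,6\rho)$, and its oscillation there is at most $C(\rho/\ell)V_\ell(y)$. If $\rho>\ell/20$, we use $|G'_\rho|\leq CV_r$ and \eqref{avg_V}. The contribution of $G'_\rho$ per unit of $\mu$ is therefore at most
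\[C\sum_{\rho\leq\ell/20}\rho^{d+1-a}\ell^{-2}V_\ell(y)^2+C\sum_{\ell/20<\rho\leq2A}\rho^{d-1-a}V_\rho(y)^2\leq C\sum_{R\leq4A}R^{-\alpha}W_R(y).\]

\emph{Step 4: the contribution of the long segments.} Let $u_R(y)$ be the average of $\sum_i|w_{i,R}|$ over $B(y,2\rho)$. By Lemma~\ref{lem_drain},
\[\Big(\sum_{R>\rho}u_R\Big)^2\leq2\sum_{R>\rho}u_R\sum_{R'\geq R}u_{R'}\leq C\sum_{R>\rho}u_RV_R.\]
The remaining contribution is therefore at most
\[C\sum_R\sum_iV_R(Y_i)\int H_R|w_{i,R}|,\qquad\textrm{where}\quad H_R=\sum_{\rho\leq R\wedge\diam\Gamma}\rho^{-a}\one_{\Gamma+B_{5\rho}}.\]
By \eqref{length} and Fubini's theorem, the length of $\Sigma\cap(\Gamma+B_{5\rho})$ is at most $C\mu(\Sigma+B_{6\rho})$ for every segment $\Sigma$. Since $\rho^{-a}\leq R^{d-3}\rho^{-\alpha}$, summing over $\rho$ and using \eqref{depth_2} gives $\int_\Sigma H_R\leq CR^{d-3}D_R(\Sigma)^\lambda$. By \eqref{drain_1}, the contribution is at most
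\[C\sum_R\sum_i\frac rRM_R(Y_i)\,\delta(y_{i,R},R)^\lambda\leq C\sum_R\sum_{y\in S_R}M_R(y)^2\Theta(y,R).\]
In the last step we used that $(r/R)\#\{i\colon|Y_i-y|\leq R\}\leq CM_R(y)$.\end{proof}

\subsection{Obstructions and gaps} We now charge each obstruction to points of the excursion, in a way that involves only their past. Let $\omega=(\theta,\zeta,\varkappa)$, where $\theta$ is a unit vector, $\zeta\in\theta^\perp$, and $\varkappa>0$. For $R\in(0,\infty]$ let $\psi_R=\psi\one_{[0,7R]}$. For $y\in\R^d$ and $t\in[0,\infty]$, define the \emph{gap} $\Delta_R(y,t,\omega)\in[0,\infty]$ to be the infimum of the $u>0$ for which
\[\int_0^t\psi_R\big(\dist(\Phi_{-s}(y),\,y+\zeta+\R\theta)\big)\,\one_{\{0<(\Phi_{-s}(y)-y)\cdot\theta\leq u\}}\,|b(\Phi_{-s}(y))|\dd s>\varkappa.\]
It measures how far one has to look along a line in order to see a given amount of the past trajectory. The essential property is that
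\begin{equation}\label{monotone}\Delta_R(y,t,\omega)\;\;\textrm{is nonincreasing in $R$ and in $t$, and tends to}\;\;\Delta_\infty(y,\infty,\omega)\;\;\textrm{as}\;\;R,t\to\infty.\end{equation}
The limit follows from monotone convergence. We let
\[f_R(y,t,\omega)=R^{-1}\Delta_R(y,t,\omega)\,\one_{\{\Delta_R(y,t,\omega)\leq16R\}}.\]

\begin{prop}\label{prop_gap} There is a finite measure $\mathsf{m}$, which does not depend on $r$, $A$, or $S$, such that every excursion of $b$ with $\tau<\infty$ satisfies
\[\mcI(\Gamma_x)\wedge1\leq CJ(x)+C\int_0^\tau\sum_{R\leq C_1A}W_R(\gamma_t)\Big(R^{-\beta}+R^{1-d}\int f_R(\gamma_t,t,\omega)\,\mathsf{m}(\mathrm{d}\omega)\Big)|b(\gamma_t)|\dd t.\]
\end{prop}

\begin{proof} For $\delta>0$ let $\mathsf{m}_\delta(\mathrm{d}\omega)=\mathrm{d}\theta\,\psi(|\zeta|)\,\mathrm{d}\zeta\,\delta^{-1}e^{-\varkappa/\delta}\,\mathrm{d}\varkappa$. Its mass is finite because $\beta>d-1$, and it does not depend on $\delta$. We claim that, if $(y,R)$ is $\delta$-obstructed, then
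\begin{equation}\label{gap_1}\delta\leq C\int_0^\tau\one_{B(y,20R)}(\gamma_t)\Big(R^{-\beta}+R^{1-d}\int f_R(\gamma_t,t,\omega)\,\mathsf{m}_\delta(\mathrm{d}\omega)\Big)|b(\gamma_t)|\dd t.\end{equation}
Since $\sum_{y\in S_R}W_R(y)\one_{B(y,20R)}\leq CW_R$, the claim and Proposition~\ref{prop_cost} give the result with $\mathsf{m}=\sum_\delta\delta^{\lambda-1}\mathsf{m}_\delta$. The sum is over $\delta=2^{-j}\delta_0$, and it is finite because $\lambda>1$.

To prove \eqref{gap_1}, let $\Psi(z)=\int\psi_R(|z'-z|)\,\mu(\mathrm{d}z')$. Since $\beta<d$,
\[\int_{B(y,2R)}\Psi\leq CR^{d-\beta}\mu(B(y,20R)).\]
If $\Psi>\delta/2$ on a subset of $B(y,2R)$ of measure $\ve_0R^d/2$, then the first term in \eqref{gap_1} suffices. Otherwise there is a subset of $B(y,2R)$ of measure at least $\ve_0R^d/2$ whose points $z$ are blocked and satisfy $\Psi(z)\leq\delta/2$.

Fix such a point $z$. Depth increases with the segment, so for at least half of the directions $\theta$ both of the segments $[z,z\pm R\theta]$ have depth larger than $\delta$. For the line $\mathsf{L}=z+\R\theta$, define a measure on $[0,\tau]$ by
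\[\mu_{\mathsf{L}}(\mathrm{d}t)=\psi_R(\dist(\gamma_t,\mathsf{L}))\,|b(\gamma_t)|\dd t.\]
The points of $\Gamma$ that lie behind $z$ contribute at most $\Psi(z)$ to the depth of a segment issuing from $z$. Hence, for both signs,
\begin{equation}\label{gap_2}\mu_{\mathsf{L}}\big(\{t\colon0<\pm(\gamma_t-z)\cdot\theta\leq8R\}\big)\geq\delta/2.\end{equation}
We have shown that the pairs $(z,\theta)$ with $z\in B(y,2R)$ that satisfy \eqref{gap_2} have measure at least $cR^d$.

Now fix a line $\mathsf{L}$ with direction $\theta$. Sample a Poisson process of times with intensity $\delta^{-1}\mu_{\mathsf{L}}$, and project the corresponding points $\gamma_t$ onto $\mathsf{L}$. If $z\in\mathsf{L}\cap B(y,2R)$ satisfies \eqref{gap_2}, then with probability at least $(1-e^{-1/2})^2$ there are projections within $8R$ on both sides of $z$. In that case $z$ lies in an interval between two neighboring projections. This interval has length at most $16R$, and its ends come from points of $B(y,20R)$. Take the earliest time that projects to each end, and charge the interval to the later of these two times. The length of the interval is then the distance from the projection of the charged time to the nearest \emph{earlier} projection on one side.

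For a fixed time $t$, the distance to the nearest earlier projection in the direction $\pm\theta$ exceeds $u$ with probability
\[\exp\Big(-\delta^{-1}\mu_{\mathsf{L}}\big(\{s<t\colon0<\pm(\gamma_s-\gamma_t)\cdot\theta\leq u\}\big)\Big).\]
It therefore has the law of $\Delta_R(\gamma_t,t,(\pm\theta,\zeta,\varkappa))$, where $\zeta\in\theta^\perp$ is defined by $\gamma_t+\zeta\in\mathsf{L}$, and $\varkappa$ is exponential with mean $\delta$. By the Mecke formula \cite[Theorem~4.1]{LasPen}, the set of $z\in\mathsf{L}\cap B(y,2R)$ that satisfy \eqref{gap_2} has length at most
\[\frac{CR}{\delta}\sum_\pm\int_0^\tau\one_{B(y,20R)}(\gamma_t)\int_0^\infty f_R\big(\gamma_t,t,(\pm\theta,\zeta,\varkappa)\big)\,\delta^{-1}e^{-\varkappa/\delta}\dd\varkappa\;\mu_{\mathsf{L}}(\mathrm{d}t).\]
Integrate over all lines, parametrized for each $t$ by $(\theta,\zeta)$, and compare with the lower bound $cR^d$. This gives \eqref{gap_1}.\end{proof}

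\section{The choice of the sources}\label{sec_sources}

This section proves the following estimate, first for $a>2$ and then for $a=0$.

\begin{prop}\label{prop_sources} Assume \eqref{steady}. There is a function $\ve(r)$, tending to zero as $r\to\infty$, with the following property. For every large $r$ and every $A\geq r$ there are an integer $n$, a set $S$ of $n$ points, and a source field $h$, with $(S,h)$ possibly random but independent of $(b^0,b^1)$, such that for every $\phi\geq1$,
\[\mcE(\phi)\leq Cnr\left(1+\phi^2\ve(r)\right)\qquad\textrm{and}\qquad\E|S+B_{2A}|\leq CnrA^{d-1}.\]
\end{prop}

It is essential that $\ve(r)$ does not depend on $A$.

\subsection{The Cauchy walk} Let $Y_1=0$, and let the increments $Y_{i+1}-Y_i$ be independent isotropic Cauchy variables of scale $r$. The sum of $l$ increments has density
\begin{equation}\label{cauchy}c_d\,lr\left((lr)^2+|y|^2\right)^{-\frac{d+1}{2}}.\end{equation}
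The next lemma says that, seen from a point at distance $R$, the walk is dominated by a walk started at that point with its first $R/r$ steps erased. These sets decrease with $R$.

\begin{lem}\label{lem_cauchy} Let $T\colon\R^d\to[0,\infty]$ be Borel, and write $T(S')=\min_{S'}T$ for finite sets $S'$. For $R\in\mcR$ let $F_R\colon[0,\infty]\to[0,\infty)$ be Borel. Suppose that $\sum_RF_R(t_R)\leq\Lambda$ for every nondecreasing sequence $(t_R)_{R\in\mcR}$. Then
\[\sum_{R\leq nr}R^{1-d}\int_{\R^d}\E\left[W_R(y)F_R(T(S-y))\right]\dd y\leq C\Lambda nr.\]
\end{lem}

\begin{proof} Let $Q$ be the law of the walk $(Y_i-y)_{i\leq n}$ under $\P\otimes\mathrm{d}y$, and denote the translated walk again by $(Y_i)$. The measure $Q$ is invariant under reversal of the indices. Under $Q$, each $Y_i$ is distributed according to Lebesgue measure, and given $Y_i$ the past and the future are independent Cauchy walks. Write $T_{i,j}=T(\{Y_i,\ldots,Y_j\})$ and
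\[m_R=(r/R)\,\#\{i\colon|Y_i|\leq20R\}.\]

\emph{Step 1: reduction.} It suffices to prove that, for $p=2d+2$,
\begin{equation}\label{cau_1}\sum_{R\leq4nr}R^{1-d}\,Q\left[\one_{\{m_R>0\}}(1+m_R)^pF_R(T_{1,n})\right]\leq C\Lambda nr.\end{equation}
Indeed, $M_R(0)\leq C\sum_{j\geq0}2^{-j}m_{2^jR}$. Let $j$ maximize $2^{-j/2}(1+m_{2^jR})$, and let $R'=2^jR$. Then $1+M_R(0)\leq C(1+m_{R'})$ and $2^j\leq(1+m_{R'})^2$. The second inequality forces $R'\leq4nr$ when $j\geq1$. Consequently,
\[R^{1-d}W_R(0)\leq C2^{-j}(R')^{1-d}\one_{\{m_{R'}>0\}}(1+m_{R'})^p.\]
For each $j$, apply \eqref{cau_1} to the shifted family $R'\mapsto F_{2^{-j}R'}\one_{\{R'\geq2^jr\}}$, which satisfies the same hypothesis. Summing over $j$ gives the lemma.

\emph{Step 2: two estimates at one scale.} Fix $R$, and let $k=R/r$ and $B=\overline B_{20R}$. By \eqref{cauchy}, a Cauchy walk started anywhere visits $B$ at most $Ck$ times on average. By the Markov property, the $l$-th moment of the number of visits is at most $C_lk^l$.

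Let $\mathsf{v}_i$ be the mean volume of $\{Y_1,\ldots,Y_i\}+2B$ for a walk started at the origin, with $\mathsf{v}_0=0$. Equivalently, $\mathsf{v}_i$ is the measure of the event that one of the first $i$ points lies in $2B$, when the starting point is distributed according to Lebesgue measure. After a visit to $2B$, the walk spends on average at least $ck$ of its next $k$ steps in $3B$. Hence $ck\,\mathsf{v}_k\leq2k|3B|$, and $\mathsf{v}_k\leq CR^d$. The increment $\mathsf{v}_i-\mathsf{v}_{i-1}$ is the integral over $y\in2B$ of the probability that a walk from $y$ avoids $2B$ for $i-1$ steps. It is therefore nonincreasing, and
\begin{equation}\label{cau_2}\mathsf{v}_i-\mathsf{v}_{i-1}\leq CR^d/k\;\;\textrm{for every}\;\;i\geq k.\end{equation}

\emph{Step 3: removing the past.} Let $m_R>0$, and let $i_*$ attain the minimum in $T_{1,n}$. At least half of the visits to $B$ occur in $[1,i_*]$, or at least half occur in $[i_*,n]$. By reversal it suffices to treat the event that the first alternative holds for some minimizer $i_*$. Note that $T_{1,n}=T_{i,n}$ for every $i\leq i_*$. Let $N_i$ be the number of visits to $B$ in $[1,i]$, and let
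\[\xi_i=k^{-1}\one_B(Y_i)(N_i/k)^{p-1},\qquad\xi_i'=\fint_B\one\{i\;\textrm{is the first index with}\;Y_i\in z+2B\}\dd z.\]
We have $\sum_{i\leq i_*}\xi_i\geq p^{-1}(m_R/2)^p$. We also have $\sum_{i\leq i_*}\xi'_i=1$, because $B\subseteq z+2B$ for $z\in B$. Thus, on the event under consideration,
\[(1+m_R)^pF_R(T_{1,n})\leq C\sum_{i=1}^n(\xi_i+\xi_i')F_R(T_{i,n}).\]
The variables $\xi_i$ and $\xi'_i$ depend only on $Y_1,\ldots,Y_i$, and they vanish unless $Y_i\in3B$. Given $Y_i$, the mean of $\xi_i$ is at most $C/k$ by Step~2. The mean of $\xi_i'$ is at most $(\mathsf{v}_i-\mathsf{v}_{i-1})/|B|$, as is seen by extending the integral in $z$ to $\R^d$. By \eqref{cau_2} this is at most $C/k$ when $i\geq k$. Since $F_R\leq\Lambda$, the terms $\xi'_i$ with $i<k$ contribute at most $\Lambda\mathsf{v}_k\leq C\Lambda R^d$ in total.

Write $\mathbf{E}_y$ for the expectation with respect to a Cauchy walk with $Y_0=y$. We have shown that the term of \eqref{cau_1} with index $R$ is at most
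\[C\Lambda R+CrR^{-d}\sum_{i=1}^n\int_{3B}\mathbf{E}_y\left[F_R(T_{0,n-i})\right]\dd y.\]

\emph{Step 4: the sum over scales.} Under $\mathbf{E}_0$, the density of $Y_k$ is at least $cR^{-d}$ on $3B$. By the Markov property, the last display is at most
\[C\Lambda R+Cr\sum_{N=k}^{5n}\mathbf{E}_0\left[F_R(T_{k,N})\right].\]
For fixed $N$, the quantity $T_{R/r,N}$ is nondecreasing in $R\leq Nr$. The hypothesis therefore gives $\sum_{R\leq Nr}F_R(T_{R/r,N})\leq\Lambda$. Summing over $R\leq4nr$ proves \eqref{cau_1}.\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_sources} for $a>2$] Let $S$ be the Cauchy walk with $n\geq C_1A/r$ points, and let $h$ be given by \eqref{source}. Apply Lemma~\ref{lem_cauchy} with $F_R=1$ at a single scale and $F_R=0$ at the others. This gives
\begin{equation}\label{src_1}\E\int W_R\leq CnrR^{d-1}\;\;\textrm{for every}\;\;R\leq nr.\end{equation}
Taking $R\in[A,2A]$ proves the bound on $\E|S+B_{2A}|$. The moment bound in Step~2 above also gives
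\begin{equation}\label{src_2}\E\Big[\sup_{B(Y_i,2r)}M_R^2\Big]\leq C\;\;\textrm{for every $i$ and $R$.}\end{equation}

Let $T_S(y)$ be the time at which the backward orbit of $y$ first meets $\overline U$. Along an excursion we have $T_S(\gamma_t)=t$ for $t<\tau$. Propositions~\ref{prop_cost} and \ref{prop_gap}, inequality \eqref{kac}, and the independence of $S$ and $b$ therefore give $\mcE(\phi)\leq C\phi^2(E_1+E_2+E_3)$, where
\begin{gather*}E_1=\E\int_{\partial U}J\dd\mathsf{a},\qquad E_2=\sum_{R\leq nr}R^{-\beta}\,\E\int W_R,\\
E_3=\E\int\!\!\int_{\R^d\setminus\overline U}\sum_{R\leq nr}R^{1-d}W_R(y)f_R(y,T_S(y),\omega)\,|b(y)|\dd y\,\mathsf{m}(\mathrm{d}\omega).\end{gather*}
By \eqref{src_2} and \eqref{src_1},
\[E_1\leq Cnr\cdot r^{d-1-\alpha}\qquad\textrm{and}\qquad E_2\leq Cnr\cdot r^{d-1-\beta}.\]
In $E_3$, the points within distance $\sqrt r$ of $U$ lie in $n$ shells, each of volume at most $Cr^{d-1/2}$. By \eqref{src_2} and $f_R\leq16$, they contribute at most $Cn\sqrt r$.

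For the remaining points, $T_S(y)$ is at least the time that the backward orbit needs to leave $B(y,\sqrt r)$. We use the stationarity of $b$ to move $y$ to the origin. Let $t_r\in(0,\infty]$ be the time at which the backward orbit of $0$ leaves $B_{\sqrt r}$, and let $T(z)$ be the time at which it first meets $\overline B(z,r)$. The remaining part of $E_3$ is at most
\begin{equation}\label{src_3}\E\left[|b(0)|\int\sum_{R\leq nr}R^{1-d}\int_{\R^d}W_R(y)F_R(T(S-y))\dd y\,\mathsf{m}(\mathrm{d}\omega)\right],\qquad F_R(t)=f_R(0,t,\omega)\one_{\{t\geq t_r\}}.\end{equation}
Fix $b$ and $\omega$. We check the hypothesis of Lemma~\ref{lem_cauchy}. Let $(s_R)$ be nondecreasing, and let $R_0$ be the first scale at which $F_R(s_R)\neq0$, if there is one. By \eqref{monotone}, for every $R\geq R_0$,
\[\Delta_R(0,s_R,\omega)\leq\Delta_{R_0}(0,s_{R_0},\omega)\leq16R_0\wedge\Delta_r(0,t_r,\omega).\]
Summing a geometric series, we find that
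\[\sum_RF_R(s_R)\leq\Lambda_r:=2\left(16\wedge r^{-1}\Delta_r(0,t_r,\omega)\right)\one_{\{\Delta_\infty(0,\infty,\omega)<\infty\}}.\]
Lemma~\ref{lem_cauchy} now bounds \eqref{src_3} by $Cnr\,\E[|b(0)|\int\Lambda_r\dd\mathsf{m}]$. Because the flow is global, $t_r\to\infty$ as $r\to\infty$. Hence $\Lambda_r\to0$ pointwise, by \eqref{monotone}. By dominated convergence, the function
\[\ve(r)=r^{d-1-\beta}+r^{-1/2}+\E\Big[|b(0)|\int\Lambda_r\dd\mathsf{m}\Big]\]
tends to zero, and we have shown that $\mcE(\phi)\leq C\phi^2nr\,\ve(r)$.\end{proof}

\subsection{A Cantor set in high dimensions} In $d\geq5$ we can afford a source set of dimension $3/2$, and Section~\ref{sec_cost} is not needed.

\begin{proof}[Proof of Proposition~\ref{prop_sources} for $a=0$ and $d\geq5$] Choose $N$ with $4^Nr\geq2A$, and let
\[S=\Big\{r\sum_{j=0}^{N-1}4^je_j\colon e_j\in\{0,1\}^3\times\{0\}^{d-3}\Big\},\qquad n=8^N.\]
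For $R\geq r$, a ball of radius $R$ contains at most $C(R/r)^{3/2}$ points of $S$. Moreover,
\begin{equation}\label{can_1}V_R\leq Cr^{-1/2}R^{5/2-d}\qquad\textrm{and}\qquad|S+B_{R\wedge2A}|\leq Cnr^{3/2}R^{d-3/2}.\end{equation}
The second estimate implies the bound on $|S+B_{2A}|$. Let $w^{\mathrm{f}}$ be the flow of Lemma~\ref{lem_drain} when every segment is admissible. We call the associated polygonal paths \emph{free}, and we let $h=q*w^{\mathrm{f}}$.

Let $\Gamma$ be an excursion from $x$ with $\tau<\infty$, or the single point $x$. Let $\mu'$ be its arc length measure plus a unit mass at $x$, and let
\[p_{i,R}=R^{1-d}\mu'(B(Y_i,3R)).\]
Call a segment admissible if it misses $\Gamma+B_2$. The set $(\Gamma+B_2)\cap B(Y_i,2R)$ is covered by at most $C\mu'(B(Y_i,3R))$ balls of radius three. Hence the pairs $(z,u)\in B(Y_i,R)\times B_R$ whose segment is not admissible have measure at most $Cp_{i,R}R^{2d}$. It follows that Lemma~\ref{lem_drain} applies if every $p_{i,R}$ is smaller than a constant $c_0$.

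Suppose that this is the case, and let $w$ be the resulting flow. The field $G=w^{\mathrm{f}}-w$ is divergence-free, and $q*G=h$ on $\Gamma+\overline B_1$. We couple the paths that define $w$ with the free paths by rejection sampling. The two paths from $Y_i$ agree up to $Z_{2R}$ unless the free path has an inadmissible segment or a vertex that is not open, at some scale $R'\leq2R$. This has probability at most $C\sum_{R'\leq2R}p_{i,R'}$. Write $G=\sum_RG_R$ according to the scale of the segments, with the initial segments included in $G_r$. Then
\[\|G_R\|_{L^1}\leq CrR\sum_i\sum_{R'\leq2R}p_{i,R'}\qquad\textrm{and}\qquad\sum_{R'\geq R}|G_{R'}|\leq CV_R.\]
By \eqref{cm} and \eqref{can_1},
\begin{equation}\label{can_2}\mcI(\Gamma)\leq C\|G\|_{L^2}^2\leq C\sum_Rr^{1/2}R^{7/2-d}\sum_ip_{i,R}\leq C\sum_Rr^{-1}R^{6-2d}\mu'(S+B_{3R}).\end{equation}
When $\Gamma=\{x\}$ every $p_{i,R}$ is small, so \eqref{can_2} gives $\mcI(\{x\})\leq Cr^{5-2d}$. For a general excursion, either \eqref{can_2} holds or some $p_{i,R}\geq c_0$. Therefore
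\[\phi^2\mcI(\Gamma)\wedge1\leq C\sum_R\left(R^{1-d}+\phi^2r^{-1}R^{6-2d}\right)\mu'(S+B_{3R}).\]
By \eqref{kac} and \eqref{can_1}, the expected integral of $\mu'(S+B_{3R})$ against $\Pi_b$ is at most $Cnr^{3/2}R^{d-3/2}$. Since $d\geq5$, both sums over $R$ converge, and $\mcE(\phi)\leq Cnr(1+\phi^2r^{4-d})$.\end{proof}

\section{The proof of percolation}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}] Propositions~\ref{prop_compare} and \ref{prop_sources} give
\[\phi nr\leq2\,\E\left[\Pi_b(\textrm{long})\right]+Cnr\left(1+\phi^2\ve(r)\right).\]
Hence, for every large $\phi$, there is $r_\phi$ such that, for every $A\geq r\geq r_\phi$,
\begin{equation}\label{final}\E\left[\Pi_b(\textrm{long})\right]\geq\phi nr/4.\end{equation}

Let $\capa_A(r)$ be the mean flux of the streamlines that leave $\partial B_r$ and reach distance $A$ from their starting point before returning to $\overline B_r$. A long excursion starts on one of the $n$ spheres and avoids the corresponding ball. By stationarity and \eqref{final}, $\capa_A(r)\geq\phi r/4$ for every $A\geq r$. As $A\to\infty$, the quantity $\capa_A(r)$ decreases to the mean flux of the streamlines that are unbounded and never return to $\overline B_r$. Apply \eqref{kac} to a single ball with $H=|b|\one_{B_L}$, and let $A\to\infty$. This shows that almost every such streamline has finite length in each ball $B_L$. Being unbounded, it tends to infinity. Therefore
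\[\capa(r)\geq\phi r/4\;\;\textrm{for every}\;\;r\geq r_\phi.\]
Since $\phi$ is arbitrarily large, this proves the first part of \eqref{main_2}. It also proves \eqref{main_1}, because by stationarity
\[0<\capa(r)\leq\mathsf{a}(\partial B_r)\,\E\left[|b(0)|\one_{\{|X_t|\to\infty\}}\right].\]

Finally, by \eqref{kac} and Proposition~\ref{prop_sources}, we have $\E\int\tau\dd\Pi_b\leq CnrA^{d-1}$. The excursions with $\tau>A^{d-1}$ therefore have mean flux at most $Cnr$. Fix $\phi$ so large that, by \eqref{final}, the long excursions with $\tau\leq A^{d-1}$ have mean flux at least $nr$, and fix $r=r_\phi$. By stationarity and the Cauchy--Schwarz inequality,
\[nr\leq n\,\mathsf{a}(\partial B_r)\,\E\left[|b(0)|^2\right]^{1/2}\P\Big(\sup_{s\leq A^{d-1}}|X_s|\geq A\Big)^{1/2}\;\;\textrm{for every}\;\;A\geq r.\]
This is the second part of \eqref{main_2}, and the proof is complete.\end{proof}

\end{document}
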